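# Noncommutative crepant resolutions of a threefold need not be connected by mutations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the conjecture that the noncommutative crepant resolutions (NCCRs) of a three-dimensional Gorenstein singularity are connected by mutations, as its crepant resolutions are connected by flops. We construct an invariant of mutation and use it to disprove the conjecture. We give an explicit isolated canonical singularity $R$ which has NCCRs, none of which can be joined to its opposite by mutations and $R$-linear Morita equivalences. In the 2-Calabi–Yau category $\underline{\mathrm{CM}}\,R$, all maximal rigid objects are cluster-tilting, and they form at least six mutation classes.

## 1 Introduction

A cluster algebra [FZ] is built from a single cluster by repeated mutation. In its categorification by a Hom-finite 2-Calabi–Yau (2-CY) triangulated category, clusters become cluster-tilting objects, and mutation exchanges one indecomposable summand for another [BMRRT, BIRS, IY].

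Two questions decide how closely the category follows the algebra. The first is whether maximal rigid objects are cluster-tilting. This holds once there is one cluster-tilting object [BIRS, ZZ]. Xu and Ouyang [XO] proved it for maximal rigid objects without loops when the Auslander–Reiten quiver is connected. The second question is whether any two cluster-tilting objects are connected by mutations. This is true for cluster categories of hereditary algebras [BMRRT], and false for a cluster category of the Markov quiver [Pl].

For the 2-CY categories of singularity theory, geometry suggests a positive answer to the second question. Let $R$ be a complete local Gorenstein isolated singularity of dimension three. The stable category $\underline{\mathrm{CM}}\,R$ is 2-CY, and its cluster-tilting objects give NCCRs in the sense of Van den Bergh [VdB, Iy]. Mutation of NCCRs [IR, IW1] is the counterpart of a flop, and any two projective crepant resolutions of $\operatorname{Spec}R$ are connected by flops [Ko, Ka]. This leads to the following statement, which is recorded as open in [NV, §1.1].

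**Conjecture.** *Any two NCCRs of a complete local Gorenstein threefold singularity are connected by mutations.*

It was proved for terminal singularities by Wemyss and Iyama–Wemyss [We, IW2]. Nordskova and Van den Bergh [NV] recently proved it for anticanonical cones over del Pezzo surfaces; see [NV, §1.3] for independent work of Bousseau. Mutation classes over general isolated singularities are studied by Hara and Hirano [HH]. We show that the conjecture is false.

**Main Theorem** (Theorem 3.8, Corollary 3.9). *Let $p,q\in\mathbb C[x,y]$ be coprime forms of degrees $3$ and $4$, where $p$ has distinct roots; for instance $p=x^3+y^3$ and $q=x^4$. Put*
$$R=\Big(\mathbb C[[x,y,z,u]]\big/\big(u^2-z^6-zp-q\big)\Big)^{\{\pm1\}},$$
*where $-1$ changes the sign of all four variables. Then $R$ is an isolated canonical Gorenstein singularity, and the following hold.*

1. *$R$ has an NCCR.*
2. *For every NCCR $\Lambda$ of $R$, the NCCRs $\Lambda$ and $\Lambda^{\mathrm{op}}$ are not connected by mutations and $R$-linear Morita equivalences.*
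3. *The maximal rigid objects of $\underline{\mathrm{CM}}\,R$ are cluster-tilting and form at least six mutation classes.*

The invariant is as follows. Every nonzero reflexive $R$-module has a slope in a plane tiled by triangles. The slope of a module giving an NCCR lies in the interior of a triangle, and mutation cannot move it out. Morita equivalences act by translations of the tiling. Dualizing acts by $-1$, so it exchanges the triangles pointing up with those pointing down.

Several tools are adapted from earlier work. To extend modules to a resolution we use a variant of Langton's method [La] and of the optimal extensions of Chen and Sun [CS], minimizing a quantity modelled on Wahl's local Euler characteristic [Wa]. Our NCCR is modelled on a three-block collection of Karpov and Nogin [KN]. One block is replaced by an iterated extension as in [HP, KKS], and the passage from a surface to a threefold follows the idea of [VdB, §7].

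Section 2 fixes definitions and recalls the results we use. Section 3 constructs the invariant, then the example, and then proves the theorem.

## 2 Preliminaries

We work over $\mathbb C$. A *threefold singularity* is a complete local Gorenstein $\mathbb C$-algebra of dimension three, with residue field $\mathbb C$ and an isolated singularity. Modules are finitely generated, and $M^*=\operatorname{Hom}_R(M,R)$. A module is *basic* if its indecomposable summands are pairwise non-isomorphic.

**Definition 2.1.** An object $T$ of a Hom-finite 2-CY triangulated category is *rigid* if $\operatorname{Ext}^1(T,T)=0$. A rigid object $T$ is *maximal rigid* if $T\oplus X$ is rigid only for $X\in\operatorname{add}T$. It is *cluster-tilting* if $\operatorname{Ext}^1(T,X)=0$ only for $X\in\operatorname{add}T$.

**Definition 2.2.** Let $R$ be a threefold singularity. A nonzero reflexive module $M$ *gives an NCCR* if $\operatorname{End}_R(M)$ is a maximal Cohen–Macaulay $R$-module and has finite global dimension.

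Two basic modules giving NCCRs are *adjacent* if they have the form $N\oplus X$ and $N\oplus X'$ with $X,X'$ indecomposable. *Mutation classes* are the classes of the equivalence relation generated by adjacency and by equality of $\operatorname{add}M$.

Mutation at an indecomposable summand, in the sense of [IR, IW1], produces an adjacent module. We use nothing else about it. Note that if $M$ gives the NCCR $\Lambda$, then $M^*$ gives $\Lambda^{\mathrm{op}}$.

**Theorem 2.3.** *Let $R$ be a threefold singularity.*

1. [Iy, IW1] *The category $\underline{\mathrm{CM}}\,R$ is Hom-finite and 2-CY. A module $R\oplus T$ gives an NCCR if and only if $T$ is maximal Cohen–Macaulay and cluster-tilting in $\underline{\mathrm{CM}}\,R$.*
2. [BIRS, Theorem II.1.8], [ZZ, Theorem 2.6] *If $\underline{\mathrm{CM}}\,R$ has a cluster-tilting object, then all its maximal rigid objects are cluster-tilting.*
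3. [IR, §§2, 8] *Let $M$ give an NCCR $\Lambda$. Then $\operatorname{Hom}_R(M,-)$ is an equivalence from reflexive $R$-modules to reflexive $\Lambda$-modules, and the latter have projective dimension at most one. A reflexive module $M'$ gives an NCCR if and only if $\operatorname{Hom}_R(M,M')$ is a tilting $\Lambda$-module.*

The next lemma is well known.

**Lemma 2.4.** *Let $M,M'$ be basic reflexive modules whose endomorphism algebras are $R$-linearly Morita equivalent. Then $M'\cong(M\otimes L)^{**}$ for a reflexive module $L$ of rank one.*

*Proof.* Both algebras are basic and semiperfect, so we may identify them with one $R$-algebra $\Lambda$. Put $L=\operatorname{Hom}_\Lambda(M,M')$. At a prime of height one, $\Lambda$ is a matrix algebra and $M,M'$ are its standard module. Hence $L$ has rank one, and $M\otimes L\to M'$ is an isomorphism in codimension one. ∎

We now fix the equivariant notation. Let $(S,\mathfrak m)$ be a threefold singularity, with punctured spectrum $U$. Let $G=\{1,g\}$ act on $S$, freely on $U$ and fixing a generator of $\omega_S$. Then $R=S^G$ is a threefold singularity.

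Pull-back identifies reflexive $R$-modules $N$ with equivariant vector bundles $\widetilde N$ on $U$. We have $\operatorname{End}_R(N)=\operatorname{End}_G(\widetilde N)$, and the second local cohomology of this $R$-module is $H^1(U,\mathcal End\,\widetilde N)^G$.

Let $Y\to\operatorname{Spec}S$ be an equivariant projective crepant resolution with closed fibre $E$. Then $Y\setminus E=U$, and $\omega_Y\cong\mathcal O_Y$ equivariantly. A subscript $G$ will denote equivariant Hom and Ext. For $\mathcal F,\mathcal F'\in D^b(\operatorname{coh}^GY)$, Grothendieck duality and local duality give
$$\operatorname{RHom}_R\big(\operatorname{RHom}_G(\mathcal F,\mathcal F'),R\big)\cong\operatorname{RHom}_G(\mathcal F',\mathcal F),\tag{2.1}$$
$$\mathbb D\operatorname{Ext}^i_G(\mathcal F,\mathcal F')\cong\operatorname{Ext}^{3-i}_{G,E}(\mathcal F',\mathcal F).\tag{2.2}$$
Here $\mathbb D$ is Matlis duality and the subscript $E$ indicates supports in $E$.

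A vector bundle $\mathcal T$ on a projective scheme over a complete local ring is *tilting* if $\operatorname{Ext}^{>0}(\mathcal T,\mathcal T)=0$ and $\operatorname{RHom}(\mathcal T,-)$ kills no nonzero object of $D^-(\operatorname{coh})$. This functor is then an equivalence onto $D^-(\operatorname{mod}\operatorname{End}\mathcal T)$, and it restricts to the bounded categories [TU, §3]. The same holds equivariantly.

An equivariant tilting bundle $\mathcal T$ on $Y$ yields an NCCR of $R$. Indeed, $\operatorname{End}_G(\mathcal T)$ is maximal Cohen–Macaulay by (2.1), so it equals $\operatorname{End}_G(\mathcal T|_U)$. It has finite global dimension because $Y$ is regular.

## 3 Main Proof

We first construct the invariant under the following hypotheses.

**Setting 3.1.** Let $S,G,R,Y,E$ be as in Section 2, and assume:

- $E$, with its reduced structure, is a prime divisor, and $\mathcal O_Y(-E)$ is globally generated;
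- $\gamma\subset E$ is a $G$-stable smooth rational curve with $E\cdot\gamma=0$;
- $g$ acts nontrivially on $\gamma$, and its two fixed points on $\gamma$ lie in the same connected component of $Y^g$.

Write $j:U\to Y$ for the inclusion. For an equivariant vector bundle $\mathcal N$ on $U$, a *lattice* is a $G$-stable coherent reflexive subsheaf of $j_*\mathcal N$ which restricts to $\mathcal N$ on $U$. Call a $G$-stable coherent subsheaf $\mathcal M_0$ of a lattice $\mathcal M$ *large* if $\mathcal M/\mathcal M_0$ is supported on $\gamma$ or on finitely many closed points.

**Lemma 3.2.** *There is a lattice $\mathcal M$ such that $\operatorname{Hom}_G(\mathcal M_0,j_*\mathcal N/\mathcal M)=0$ for all large $\mathcal M_0\subset\mathcal M$.*

*Proof.* For a coherent sheaf $\mathcal F$ supported on $E$, put
$$\deg\mathcal F=\chi(\mathcal F)-\chi(\mathcal F(E)).$$
This function is additive. It is nonnegative on sheaves of dimension at most one, since $-E$ is nef. It vanishes on $\mathcal M/\mathcal M_0$ whenever $\mathcal M_0$ is large.

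Choose a section $t\in\mathfrak m$ of $\mathcal O_Y(-E)$ whose zero divisor $D$ does not contain $E$. Then $D\cap E$ is a nonempty curve. The module $P=H^0(U,\mathcal N/t\mathcal N)$ is finitely generated, since $H^0(U,\mathcal N)$ is finitely generated and $H^1(U,\mathcal N)$ has finite length.

If $\mathcal L$ is a lattice, its restriction $\mathcal L_D$ has no embedded points, so $H^0(\mathcal L_D)\subset P$. Define
$$\delta(\mathcal L)=\operatorname{length}\big(P/H^0(\mathcal L_D)\big)+\operatorname{length}H^1(\mathcal L_D)\in\mathbb Z_{\ge0}.$$
For lattices $\mathcal L\subset\mathcal L'$, the map $\mathcal L_D\to\mathcal L'_D$ is injective. As $H^2$ vanishes on $D$, the long exact sequence gives
$$\delta(\mathcal L)-\delta(\mathcal L')=\deg(\mathcal L'/\mathcal L).\tag{3.1}$$

Let $d$ be the minimum of $\delta$. We claim that there is no infinite chain $\mathcal L^1\supsetneq\mathcal L^2\supsetneq\cdots$ of lattices with $\delta=d$. In such a chain, every $\mathcal L^i_D$ contains the subsheaf $\mathcal P$ generated by $\mathfrak m^dP$. Since $U$ is quasi-affine, $\mathcal L^1_D/\mathcal P$ is supported on $D\cap E$, and so has finite length at a generic point of this curve. But each $\mathcal L^i/\mathcal L^{i+1}$ has support $E$, by reflexivity. Thus the sheaves $\mathcal L^i_D$ decrease strictly at that point, which is impossible.

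We may therefore choose $\mathcal M$ minimal for inclusion among the lattices with $\delta=d$. Suppose that an equivariant map $\mathcal M_0\to j_*\mathcal N/\mathcal M$ has image $\mathcal F\ne0$ and kernel $\mathcal K$. Since $\mathcal M$ is reflexive, $\mathcal F$ has dimension two. Hence $\mathcal K^{\vee\vee}$ is a lattice properly contained in $\mathcal M$. The quotient $\mathcal K^{\vee\vee}/\mathcal K$ has dimension at most one, so
$$\deg\mathcal F=\deg(\mathcal M/\mathcal K)\ge\deg(\mathcal M/\mathcal K^{\vee\vee})=\delta(\mathcal K^{\vee\vee})-d>0.$$
Let $\mathcal M'$ be the reflexive hull of the preimage of $\mathcal F$ in $j_*\mathcal N$. By (3.1), we have $d-\delta(\mathcal M')\ge\deg\mathcal F>0$. This contradicts the definition of $d$. ∎

**Proposition 3.3.** *Let $M$ give an NCCR $\Lambda$ of $R$. Then $\widetilde M$ extends to an equivariant vector bundle $\mathcal M$ on $Y$ such that:*

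1. *$\operatorname{End}_G(\mathcal M)=\Lambda$, and $\Phi=\operatorname{RHom}_G(\mathcal M,-):D^b(\operatorname{coh}^GY)\to D^b(\operatorname{mod}\Lambda)$ is an equivalence;*
2. *$H^1(\gamma,\mathcal End\,\mathcal M|_\gamma)^G=0$.*

*Proof.* Take the lattice of Lemma 3.2 for $\mathcal N=\widetilde M$. Its local cohomology sheaves are $\mathcal H^0_E(\mathcal M)=0$ and $\mathcal H^1_E(\mathcal M)=j_*\mathcal N/\mathcal M$. Hence $\operatorname{Ext}^1_{G,E}(\mathcal M_0,\mathcal M)=0$ for large $\mathcal M_0$, and (2.2) gives $\operatorname{Ext}^2_G(\mathcal M,\mathcal M_0)=0$.

For $\mathcal M_0=\mathcal M$, the local cohomology sequence shows that $\operatorname{End}_G(\mathcal M)=\Lambda$. It also embeds $\operatorname{Ext}^1_G(\mathcal M,\mathcal M)$ in $H^1(U,\mathcal End\,\widetilde M)^G$, which vanishes since $\Lambda$ is Cohen–Macaulay. The groups $\operatorname{Ext}^{\ge3}_G(\mathcal M,\mathcal M)$ vanish by (2.2). Altogether,
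$$\operatorname{Ext}^{>0}_G(\mathcal M,\mathcal M)=0,\qquad\operatorname{Ext}^1_G(\mathcal M,\mathcal M/\mathcal M_0)=0\quad\text{for large }\mathcal M_0.\tag{3.2}$$

We show that $\mathcal M$ is free at every closed point $y$. If $gy\neq y$, apply (3.2) to the sum of the fibres of $\mathcal M$ at $y$ and $gy$. This gives $\operatorname{Ext}^1(\mathcal M_y,\mathbb C_y)=0$, so $\mathcal M_y$ is free.

If $gy=y$, the reflexive module $\mathcal M_y$ has an equivariant minimal resolution
$$0\to\mathcal O_{Y,y}\otimes W_1\xrightarrow{\ \psi\ }\mathcal O_{Y,y}\otimes W_0\to\mathcal M_y\to0.$$
Applying (3.2) to the fibre at $y$ gives $\operatorname{Hom}_G(W_1,W_0)=0$. Suppose $W_1\neq0$. Then $g$ acts on $W_0$ and $W_1$ by opposite signs, so the entries of $\psi$ are anti-invariant and vanish on $Y^g$. Since $g$ preserves the volume form, $Y^g$ is a curve at $y$. Thus $\mathcal M$ fails to be locally free along a curve, which is impossible for a reflexive sheaf on a regular threefold.

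So $\mathcal M$ is a vector bundle, and (2) follows from (3.2) with $\mathcal M/\mathcal M_0=\mathcal M|_\gamma$.

For generation we use the indecomposability argument of [BKR]. Let $\mathcal L$ be an equivariant line bundle. The complex $\Phi\mathcal L$ is nonzero, and it is perfect because $\Lambda$ has finite global dimension. In the triangle
$$\Phi\mathcal L\otimes^{\mathbf L}_\Lambda\mathcal M\to\mathcal L\to\mathcal K\to$$
we have $\Phi\mathcal K=0$, hence $\operatorname{RHom}_G(\mathcal K,\mathcal M)=0$ by (2.1). The triangle therefore splits, and $\mathcal K=0$ because $\mathcal L$ is indecomposable. Equivariant line bundles generate $D^b(\operatorname{coh}^GY)$ as a thick subcategory, so $\mathcal M$ does too. ∎

For a nonzero reflexive $R$-module $N$, extend $\det\widetilde N$ to a line bundle $\mathcal L$ on $Y$, and define the *slope*
$$\mu_\gamma(N)=\frac{\mathcal L\cdot\gamma}{2\operatorname{rk}N}.$$
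It does not depend on the extension, since $E\cdot\gamma=0$.

If an equivariant line bundle on $\gamma$ has degree $d$, then $g$ acts on its fibres at the two fixed points by signs whose product is $(-1)^d$. For an equivariant line bundle on $Y$ these signs agree, by Setting 3.1, so its degree on $\gamma$ is even. Thus for reflexive $L$ of rank one,
$$\mu_\gamma(L)\in\mathbb Z,\qquad\mu_\gamma\big((N\otimes L)^{**}\big)=\mu_\gamma(N)+\mu_\gamma(L),\qquad\mu_\gamma(N^*)=-\mu_\gamma(N).\tag{3.3}$$

**Theorem 3.4.** *In Setting 3.1, let $M$ give an NCCR of $R$. Then $\mu_\gamma(M)\notin\mathbb Z$, and the integer $\lfloor\mu_\gamma(M)\rfloor$ depends only on the mutation class of $M$.*

*Proof.* First let $M$ be basic, and take $\mathcal M$ as in Proposition 3.3. The restriction $\mathcal M|_\gamma$ is a sum of equivariant line bundles.

*Step 1: their degrees lie in an interval $[2k,2k+2]$ with $k\in\mathbb Z$.*

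By Serre duality, an equivariant line bundle on $\gamma$ has a nonzero invariant class in $H^1$ if its degree is at most $-3$. The same is true in degree $-2$ if its signs are $(-,-)$, which are the signs of $\omega_\gamma$. So Proposition 3.3(2) shows that the degrees of two summands differ by at most two, and that summands whose degrees differ by exactly two have the same signs.

If the assertion fails, the extreme degrees are $2k-1$ and $2k+1$ for some $k$. Then all summands of odd degree have the same signs $(\epsilon,-\epsilon)$. Each summand of even degree has equal signs at the two fixed points. Hence the traces of $g$ on the fibres of $\mathcal M$ at these two points differ. This is impossible, because the trace is constant on connected components of $Y^g$.

Decompositions of $M$ induce decompositions of $\mathcal M$. So every nonzero summand of $M$ has slope in $[k,k+1]$.

*Step 2: if $M=N\oplus X$ with $X$ indecomposable, then $N\ne0$ and $k<\mu_\gamma(N)<k+1$.*

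Let $\mathcal M_N$ be the summand of $\mathcal M$ corresponding to $N$. If the assertion fails, all summands of $\mathcal M_N|_\gamma$ have the same degree $c\in\{2k,2k+2\}$. Let $\mathcal P_+$ and $\mathcal P_-$ be the sheaf $\mathcal O_\gamma(c-1)$ with its two equivariant structures. Then
$$\operatorname{Hom}_G(\mathcal P_+,\mathcal P_-)=0,\qquad\operatorname{RHom}_G(\mathcal M_N,\mathcal P_\pm)=0.$$

By Step 1, both complexes $\Phi\mathcal P_\pm$ are concentrated in degree $1$ if $c=2k$, and in degree $0$ if $c=2k+2$. Up to this common shift, they are nonzero $\Lambda$-modules of finite length. All their composition factors are the simple module belonging to $X$. Mapping the top of one to the socle of the other gives a nonzero morphism $\Phi\mathcal P_+\to\Phi\mathcal P_-$. This contradicts the full faithfulness of $\Phi$.

The slope of a direct sum is a weighted average of the slopes of its summands. By the two steps, every module with additive closure $\operatorname{add}M$ has slope in $(k,k+1)$. Moreover $k=\lfloor\mu_\gamma(N)\rfloor$ is determined by $N$, so adjacent modules have the same $k$. ∎

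We turn to the example. From now on,
$$f=zp+q,\qquad S=\mathbb C[[x,y,z,u]]/(u^2-z^6-f),\qquad g=-1,\qquad R=S^G,$$
with $p,q$ as in the Main Theorem. The involution $g$ acts freely on $U$ and fixes $dx\,dy\,dz/u$. The plane quartic $Q=\{f=0\}$ is irreducible, and its only singularity is an ordinary triple point at $(0:0:1)$.

Consider the surface $E_0=\{w^2=f\}\subset\mathbb P(1,1,1,2)$. It has a single singular point $o$, of type $D_4$. The projection to $\mathbb P(1,1,2)$ given by $(x:y:w)$ is birational, with inverse $z=(w^2-q)/p$. The equations $p=0$ and $w^2=q$ define six points, two on each of three rulings.

Let $Z$ be the blow-up of the Hirzebruch surface $\mathbb F_2$ in these points. Write $\sigma$ for the negative section, $F$ for a fibre, and $e_1,\dots,e_6$ for the exceptional curves. Put $h=\sigma+2F$, so that $K=K_Z=-2h+\sum e_i$. The three rulings have strict transforms
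$$\rho_1=F-e_1-e_2,\qquad\rho_2=F-e_3-e_4,\qquad\rho_3=F-e_5-e_6.$$
The sections $xp,\ yp,\ w^2-q$ generate $\mathcal O(-K)$, and $K^2=2$. The resulting map $Z\to E_0$ is the minimal resolution. It contracts $\sigma,\rho_1,\rho_2,\rho_3$, which are the only curves of anticanonical degree zero. The involution $w\mapsto-w$, again written $g$, preserves these four curves and exchanges $e_{2i-1}$ with $e_{2i}$.

**Lemma 3.5.** *The ring $S$ is a threefold singularity. Each ordering $(a,b,c)$ of the three branches of $Q$ at its triple point gives a resolution $Y_{abc}$ and a curve $\gamma_{ab}$ as in Setting 3.1. The exceptional divisor is obtained from $Z$ by contracting $\sigma$ and one of the $\rho_i$. The slopes $\mu_{ab}=\mu_{\gamma_{ab}}$ satisfy*
$$\mu_{12}+\mu_{23}+\mu_{31}=0.\tag{3.4}$$

*Proof.* Let $X\to\operatorname{Spec}S$ be the weighted blow-up with weights $(1,1,1,2)$. Its exceptional divisor is $E_0$. This is a Cartier divisor, with ideal generated by $x,y,z$.

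In the chart obtained by substituting $(xs,ys,s,ws^2)$ for $(x,y,z,u)$, the equation of $X$ is $w^2-s^2=f(x,y,1)$. The volume form becomes $dx\,dy\,ds/w$, and $g$ changes the signs of $s$ and $w$ only. Thus $X$ is crepant over $S$, and $X^g\cong Q$. The point $o$ is an isolated singularity of $X$, and $X$ is regular at the other points of $E_0$. By properness, $X\setminus\{o\}$ is regular, and hence so is $U$.

Put $\xi=w-s$ and $\eta=w+s$. Étale locally at $o$, the equation is
$$\xi\eta=\ell_1\ell_2\ell_3,$$
where the $\ell_k(x,y)$ define the branches of $Q$. We treat the ordering $(1,2,3)$. Blow up the $g$-stable ideals $(\xi,\ell_1)$ and $(\xi,\ell_1\ell_2)$. The result is a small resolution, with smooth charts
$$W_k=\{\xi_k\eta_k=\ell_k\},\qquad\xi=\xi_k\prod_{i<k}\ell_i,\qquad\eta=\eta_k\prod_{i>k}\ell_i\qquad(k=1,2,3),$$
glued by $\xi_{k+1}=1/\eta_k$. Gluing it to $X\setminus\{o\}$ gives a regular algebraic space $Y=Y_{123}$, proper and crepant over $S$.

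Over $o$ there are two smooth rational curves. The curve $\gamma_{12}$ joins the origins of $W_1$ and $W_2$, and a second curve $\gamma'$ joins those of $W_2$ and $W_3$. The involution acts by $(\xi_k,\eta_k)\mapsto(-\xi_k,-\eta_k)$. Its fixed locus in $W_k$ is the branch $\xi_k=\eta_k=\ell_k=0$. So $Y^g$ is the normalization of $Q$, which is connected.

Let $E$ be the pull-back of $E_0$. It is a prime divisor, $\mathcal O_Y(-E)$ is globally generated, and $E\cdot\gamma_{12}=0$. Its local equation is $\xi=\eta$, so it is smooth at the points of $W_1$ and $W_3$ over $o$.

In $W_2$, write $\ell_3=\alpha\ell_1+\beta\ell_2$ with units $\alpha,\beta$. The equation $\xi_2\ell_1=\eta_2\ell_3$ becomes
$$(\xi_2-\alpha\eta_2)(\ell_1-\beta\eta_2^2)=\alpha\beta\eta_2^3.$$
This is an $A_2$ singularity. Hence $E$ is a normal crepant partial resolution of $E_0$ whose only singularity is of type $A_2$. It is therefore obtained from $Z$ by contracting $\sigma$ and one $\rho_i$. In particular, $E$ is projective.

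The conormal bundle of $E$ is $\omega_E^{-1}$, and $H^2(E,\omega_E^{-n})=0$ for $n\geq1$. So an ample line bundle on $E$ lifts to all its thickenings. By Grothendieck's existence theorem for algebraic spaces [Kn], it lifts to $Y$, where it is ample. Thus $Y$ is projective, and Setting 3.1 holds.

Finally, let $D_k$ be the local Weil divisor $\xi=\ell_k=0$ at $o$. The strict transforms of $D_1,D_2,D_3$ have degrees $-1,1,0$ on $\gamma_{12}$ and $0,-1,1$ on $\gamma'$. Line bundles on the small resolution of $\widehat{\mathcal O}_{X,o}$ are determined by these two degrees, so the $D_k$ generate the class group of $\widehat{\mathcal O}_{X,o}$.

Extend $\det\widetilde N$ to a Weil divisor class on $X$, with local class $\sum m_kD_k$ at $o$. Taking strict transforms gives, for every ordering,
$$\mu_{ab}(N)=\frac{m_b-m_a}{2\operatorname{rk}N}.$$
This proves (3.4). It also shows that $\mu_{23}$ can be computed on the curve $\gamma'\subset Y_{123}$. ∎

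Fix $Y=Y_{123}$. Renumber the $e_i$ so that the contraction $\nu:Z\to E$ contracts $\Delta=\sigma+\rho_1$.

**Lemma 3.6.** *The surface $E$ has a tilting bundle $\mathcal V$ such that $\operatorname{Ext}^{>0}(\mathcal V,\mathcal V\otimes\omega_E^{-n})=0$ for all $n\ge0$.*

*Proof.* Since $\Delta$ is the fundamental cycle of a rational singularity, $\nu^*$ identifies vector bundles on $E$ with vector bundles on $Z$ that are trivial on $\Delta$. It preserves cohomology, so we work on $Z$. Degrees are taken with respect to $-K$. Fix a smooth elliptic curve $\Gamma\in|-K|$.

*Step 1: ten line bundles.* Besides the zero class, consider
$$A_1=K+h-e_1,\qquad A_2=K+h-e_2,\qquad A_i=e_i\quad(3\le i\le6),$$
$$B_1=F,\qquad B_2=F+\sigma,\qquad B_3=F+\sigma+\rho_1=h-e_1-e_2.$$
The $A_a$ have degree one and are trivial on $\Delta$. The $B_k$ have degree two. We claim that the following classes have no cohomology.

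| class | self-intersection | degree |
|---|---|---|
| $A_a-A_b$ for $a\ne b$ | $-2$ | $0$ |
| $A_a-B_k$, and $-A_i$ for $i\geq3$ | $-1$ | $-1$ |
| $-B_k$ | $0$ | $-2$ |
| $A_1,\ A_2$ | $-3$ | $1$ |

Each class $D$ in the table has $\chi(D)=0$, so it suffices to see that neither $D$ nor $K-D$ is effective. Apart from classes of negative degree, we must consider $K+B_k$, $A_1$, $A_2$ and $A_a-A_b$. The first three are negative on the nef class $h$. An effective divisor of degree zero has $g$-invariant class. But the six classes $A_a-gA_a$ are distinct, so $A_a-A_b$ is not invariant. This proves the claim.

If $-D$ has no cohomology, neither does $K+D$, and then $H^*(Z,D)=H^*(\Gamma,D|_\Gamma)$. Hence $B_k-A_a$, $B_k$ and $A_3,\dots,A_6$ have no higher cohomology. For $a=1,2$, the class $-A_a$ has $h^0=h^2=0$ by degree, and $h^1=1$ by Riemann–Roch.

These ten line bundles generate $D^b(\operatorname{coh}Z)$. Indeed, the projective bundle and blow-up formulas show that the classes
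$$0,\quad B_1,\quad B_2,\quad h,\quad h-e_1,\quad h-e_2,\quad e_3,\dots,e_6$$
generate. The sequence
$$0\to\mathcal O(B_3)\to\mathcal O(h-e_1)\oplus\mathcal O(h-e_2)\to\mathcal O(h)\to0$$
allows us to replace $h$ by $B_3$. By the table and Serre duality, $\mathcal O(h-e_1),\mathcal O(h-e_2)$ form an exceptional pair, and the other eight bundles lie in its right orthogonal. They therefore generate that orthogonal. We may then twist the pair by $K$, which gives $\mathcal O(A_1),\mathcal O(A_2)$.

*Step 2: two extensions.* On $(\sigma,\rho_1)$, the classes $B_3,B_2,B_1$ have degrees $(0,-1)$, $(-1,1)$, $(1,0)$. Identify $\Delta$ with the union of the two Schubert curves in the flag variety of $\mathbb C^3$. The tautological flag then filters $\mathcal O_\Delta^3$ with factors $\mathcal O_\Delta(B_3),\mathcal O_\Delta(B_2),\mathcal O_\Delta(B_1)$.

The two extension classes lift successively to $Z$, because line bundles of degree zero on $Z$ have no $H^2$. We obtain a bundle $\mathcal B$, trivial on $\Delta$, with subbundle $\mathcal O(B_3)$, middle factor $\mathcal O(B_2)$ and quotient $\mathcal O(B_1)$. The bundle $g^*\mathcal B$ has the same properties.

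The inclusions $\mathcal O(B_1)\subset\mathcal O(B_2)\subset\mathcal O(B_3)$ have cokernels $\mathcal O_\sigma(-1)$ and $\mathcal O_{\rho_1}(-1)$. These are killed by $\operatorname{RHom}(\mathcal B,-)$. Since $-\sigma$ and $-\Delta$ have no cohomology,
$$\operatorname{RHom}(\mathcal B,\mathcal O(B_k))\cong\operatorname{RHom}(\mathcal B,\mathcal O(B_1))\cong\mathbb C.$$
The same holds for $g^*\mathcal B$.

Thus among $\mathcal O,\mathcal O(A_a),\mathcal B,g^*\mathcal B$, the only nonzero higher Ext groups are $\operatorname{Ext}^1(\mathcal O(A_a),\mathcal O)=\mathbb C$ for $a=1,2$. Form the universal extension
$$0\to\mathcal O\to\mathcal C\to\mathcal O(A_1)\oplus\mathcal O(A_2)\to0.\tag{3.5}$$
Then $\operatorname{RHom}(\mathcal O(A_a),\mathcal C)=0$ for all $a$. Consequently
$$\mathcal V=\mathcal C\oplus\mathcal B\oplus g^*\mathcal B\oplus\bigoplus_{a=1}^6\mathcal O(A_a)$$
has no higher self-extensions. It is trivial on $\Delta$, and $g^*\mathcal V\cong\mathcal V$.

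*Step 3: the twists.* The sequence (3.5) stays nonsplit on $\Gamma$, since $H^1(K-A_a)\cong H^1(A_a)^*=0$ for $a=1,2$. Hence $\mathcal V|_\Gamma$ has no nonzero map to a line bundle of degree at most zero.

For $n\ge1$, the bundle $\mathcal V(nK)|_\Gamma$ is filtered by such line bundles. Serre duality on $\Gamma$ gives $H^1(\Gamma,\mathcal End\,\mathcal V(-nK))=0$. The required vanishing follows by induction on $n$, using the restriction sequence for $\Gamma$.

*Step 4: generation.* Let $\mathcal F\in D^-(\operatorname{coh}E)$ satisfy $\operatorname{RHom}(\mathcal V,\mathcal F)=0$, and put $\mathcal F'=\mathbf L\nu^*\mathcal F$. The sheaves $\mathcal O_\sigma(-1)$ and $\mathcal O_{\rho_1}(-1)$ are self-dual up to shift and have zero derived direct image. By the projection formula, they are left orthogonal to $\mathcal F'$.

So the three bounded above complexes $\operatorname{RHom}(\mathcal O(B_k),\mathcal F')$ are isomorphic. If they were nonzero, their top cohomology would be a quotient of a cohomology group of $\operatorname{RHom}(\mathcal B,\mathcal F')=0$. Hence they vanish. By (3.5), all ten line bundles of Step 1 are left orthogonal to $\mathcal F'$. Thus $\mathcal F'=0$, and $\mathcal F=0$. ∎

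**Proposition 3.7.** *The ring $R$ has an NCCR.*

*Proof.* Let $\mathcal V$ be the bundle just constructed. The obstruction to lifting it from $nE$ to $(n+1)E$ lies in $\operatorname{Ext}^2(\mathcal V,\mathcal V\otimes\omega_E^{-n})=0$. By Grothendieck's existence theorem, $\mathcal V$ lifts to a bundle $\mathcal W$ on $Y$.

The bundle $\mathcal T=\mathcal W\oplus g^*\mathcal W$ is equivariant and restricts to $\mathcal V^{\oplus2}$ on $E$. Lemma 3.6 and the theorem on formal functions give $\operatorname{Ext}^{>0}(\mathcal T,\mathcal T)=0$. Since $\operatorname{RHom}_G(\mathcal T,-)=\operatorname{RHom}(\mathcal W,-)$, it remains to show that $\mathcal W$ generates.

Let $0\neq\mathcal F\in D^-(\operatorname{coh}Y)$. Its derived restriction $\mathcal F_E$ is nonzero. Let $m$ be maximal with $\operatorname{Ext}^m(\mathcal V,\mathcal F_E)\ne0$. As $\mathcal V$ is tilting, $\mathcal F_E$ is represented by a complex of objects of $\operatorname{add}\mathcal V$ in degrees at most $m$. Hence $\operatorname{Ext}^{m+1}(\mathcal V,\mathcal F_E\otimes\omega_E^{-n})=0$ for all $n\geq0$.

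The inverse system $\operatorname{Ext}^m(\mathcal W,\mathcal F\otimes^{\mathbf L}\mathcal O_{nE})$ therefore has surjective transition maps and a nonzero first term. By formal functions, its limit is $\operatorname{Ext}^m(\mathcal W,\mathcal F)$, which is thus nonzero. So $\mathcal T$ is an equivariant tilting bundle, and it yields an NCCR as in Section 2. ∎

We can now disprove the conjecture. Note that $R$ is canonical, since it is Gorenstein and a finite quotient of the rational singularity $S$.

**Theorem 3.8.** *The ring $R$ has an NCCR. No NCCR $\Lambda$ of $R$ is connected to $\Lambda^{\mathrm{op}}$ by mutations and $R$-linear Morita equivalences.*

*Proof.* Existence is Proposition 3.7. For a module $M$ giving an NCCR, put
$$\varepsilon(M)=\lfloor\mu_{12}(M)\rfloor+\lfloor\mu_{23}(M)\rfloor+\lfloor\mu_{31}(M)\rfloor.$$
By Theorem 3.4, $\varepsilon$ is constant on mutation classes. The three slopes of a module of rank one are integers with sum zero, by (3.3) and (3.4). So Lemma 2.4 shows that $\varepsilon$ is also invariant under $R$-linear Morita equivalence.

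None of the three slopes of $M$ is an integer, and dualizing changes their signs. Hence
$$\varepsilon(M^*)=-3-\varepsilon(M)\neq\varepsilon(M).$$
Since $\operatorname{End}_R(M^*)\cong\operatorname{End}_R(M)^{\mathrm{op}}$, the theorem follows. ∎

**Corollary 3.9.** *The modules giving NCCRs of $R$ form infinitely many mutation classes. The maximal rigid objects of $\underline{\mathrm{CM}}\,R$ are cluster-tilting and form at least six mutation classes.*

*Proof.* Write $\mu=(\mu_{12},\mu_{23},\mu_{31})$. The curves $\gamma_{12},\gamma'$ are the images of $\rho_2,\rho_3$ in some order. The line bundles $\mathcal O(e_3)$ and $\mathcal O(e_5)$ on $E$ lift to $Y$. For these two lifts $\mathcal L$, the equivariant bundles $\mathcal L\otimes g^*\mathcal L$ have degrees $(2,0)$ and $(0,2)$ on $(\rho_2,\rho_3)$. Therefore every integer triple with sum zero is $\mu(L)$ for a reflexive $R$-module $L$ of rank one.

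Let $M$ give an NCCR. By (3.4), $\varepsilon(M)$ and $\varepsilon(M^*)$ are $-1$ and $-2$ in some order. After twisting $M$ and $M^*$ by modules of rank one, the invariant $\lfloor\mu\rfloor$ takes every value in $\mathbb Z^3$ with sum $-1$ or $-2$. This proves the first assertion. It also shows that all six nonconstant triples of signs occur as the signs of $\mu(M)$. These signs are mutation invariants.

It remains to realize the signs of a given $\mu(M)$ by a module which gives an NCCR and has a free summand. Put $\Lambda=\operatorname{End}_R(M)$ and $P=\operatorname{Hom}_R(M,R)$. The module $P$ is reflexive and is projective away from the closed point. So $\operatorname{Ext}^1_\Lambda(P,P)$ embeds in the second local cohomology of $\operatorname{End}_\Lambda(P)=R$, which is zero. Thus $P$ is a partial tilting module.

Bongartz's universal extension $0\to\Lambda\to P'\to P^r\to0$ gives a reflexive tilting module $P\oplus P'$. By Theorem 2.3(3), it comes from a module $R\oplus T$ giving an NCCR. On the punctured spectrum there is an exact sequence $0\to M\to T\to R^r\to0$. So $\mu(R\oplus T)$ is a positive multiple of $\mu(M)$. Parts (1) and (2) of Theorem 2.3 finish the proof. ∎

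**Example 3.10.** Lift the summands of $\mathcal V$ separately in Proposition 3.7. The resulting summands of the module giving the NCCR have the following slopes along $(\rho_2,\rho_3)$.

| summand of $\mathcal V$ | slope |
|---|---|
| $\mathcal O(A_3),\ \mathcal O(A_4)$ | $(\tfrac12,0)$ |
| $\mathcal O(A_5),\ \mathcal O(A_6)$ | $(0,\tfrac12)$ |
| $\mathcal O(A_1),\ \mathcal O(A_2)$ | $(\tfrac12,\tfrac12)$ |
| $\mathcal B,\ g^*\mathcal B,\ \mathcal C$ | $(\tfrac13,\tfrac13)$ |

These are the midpoints of the sides and the barycentre of the triangle with vertices $(0,0),(1,0),(0,1)$. Every summand reached by mutations has its slope in this closed triangle. The dual module belongs to the opposite triangle, which is not a translate of it.

**Remark 3.11.** Theorem 3.8 compares NCCRs as $R$-algebras, just as the theorem on flops compares resolutions over $\operatorname{Spec}R$. The automorphism $u\mapsto-u$ of $R$ changes the signs of all slopes, so $\varepsilon$ is not an invariant of the abstract ring. Also, as in cluster theory, mutation here exchanges one indecomposable summand. We make no claim about simultaneous mutation at several summands.
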